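\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\rn{\mathbb R^n}
\def\cm{\mathbb C^m}
\def\W{\mathbf W}
\def\V{\mathbf V}
\def\one{\mathbf 1}
\def\ck{\mathcal K}
\def\ct{\mathcal T}
\def\cd{\mathcal D}
\def\cp{\mathcal P}
\def\cb{\mathcal B}
\def\hh{\mathcal H}
\def\fa{\mathfrak A}
\def\ft{\mathfrak T}
\def\fn{\mathfrak N}
\def\fb{\mathfrak B}
\def\ls{\lesssim}
\def\wh{\widehat}
\newcommand{\av}[1]{\langle f\rangle_{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{\bf\Large Testing Characterizations of Singular Integrals with
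Two Matrix-Valued Measures and Their Applications
\footnotetext{2020 \emph{Mathematics Subject Classification}.
Primary 42B20; Secondary 42B35, 46E40.
\endgraf\emph{Key words and phrases}. matrix-valued measure, two-weight
inequality, $T1$ theorem, reducing operator, Hilbert transform,
Riesz transform.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\W$ and $\V$ be arbitrary $m\times m$ matrix-valued measures on $\rn$, and
let $T$ be a singular integral with a smooth Calder\'on--Zygmund kernel of
order $\lambda\in(0,n]$. We prove that $T$ is bounded from $L^2(\W)$ to
$L^2(\V)$ if a joint matrix $A_2$ condition holds and both $T$ and its adjoint
are locally bounded on constant vectors times indicators of cubes. No doubling,
invertibility, or energy condition is imposed, and common point masses are
allowed. As applications, we obtain necessary and sufficient conditions for
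the two-weight inequality with matrix-valued measures for the Hilbert,
Riesz, Cauchy, and Beurling transforms. The proof attaches a doubling sequence
of reducing operators to any matrix-valued measure, and uses it in place of the
stopping times and the positivity on which the scalar theory rests.
\end{abstract}

\section{Introduction}

Sawyer \cite{S88} showed that two-weight inequalities for fractional and
Poisson integrals can be verified by testing on cubes. Nazarov, Treil, and
Volberg conjectured a similar description for the Hilbert transform. Their
conjecture was proved by Lacey, Sawyer, Shen, and Uriarte-Tuero \cite{LSSU} and
Lacey \cite{L}, and Hyt\"onen \cite{H18} removed the restriction on common
point masses. In higher dimensions, theorems of this kind have been obtained
under energy conditions \cite{SSU}, for weights of uniformly full dimension
\cite{LW}, for doubling measures \cite{S19,ASU}, and when one measure lies on a
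curve; see \cite{LSSW} for a recent result.

Matrix weights entered the subject through multivariate stationary processes
and Toeplitz operators. Treil and Volberg \cite{TV} solved the one-weight
problem for the Hilbert transform, and even the sharp dependence on the weight
is now known \cite{DPTV,JQWX}. Much less is known for two matrix weights.
Sufficient conditions appear in \cite{K,CIM}. Liaw and Treil \cite{LT20} met
the Hilbert transform with two matrix-valued measures in the theory of finite
rank perturbations and derived a joint $A_2$ condition from its boundedness.
Culiuc and Treil \cite{CT} proved the Carleson embedding theorem for arbitrary
matrix-valued measures. With it, Bickel, Culiuc, Treil, and Wick \cite{BCTW}
characterized the bounded well localized dyadic operators by testing. This is
the closest earlier result. It does not extend to singular integrals by
averaging, because testing conditions for an average of dyadic operators do
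not pass to the individual operators. To our knowledge, for $m\ge2$ \emph{the
two-weight problem has remained open even for the Hilbert transform}.

In this article, we solve this problem. For every smooth Calder\'on--Zygmund
kernel on $\rn$ and every pair of matrix-valued measures, we prove in Theorem
\ref{main} that
$$
\fn\ls\fa+\ft+\ft^*,
$$
where $\fn$ is the operator norm, $\fa$ is a joint $A_2$ constant, and $\ft$
and $\ft^*$ are the local testing constants. For the Hilbert and the Riesz
transforms the two sides are equivalent (see Theorem \ref{riesz}).

The arguments of \cite{LSSU,L} use the sign of the derivative of the Hilbert
kernel and stopping times defined by the size of averages. With matrices, the
sign no longer prevents cancellation, and an average may be large in one
direction and small in another. We use instead an argument resembling the method that Wang,
Yang, and Zhang \cite{WYZ}, building on Frazier and Roudenko \cite{FR}, used for
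matrix-weighted Triebel--Lizorkin spaces. There one replaces the weight on
each cube by its reducing operator, compares different cubes through the
doubling property, and asks the kernel for enough decay to beat the doubling
exponent. Our measures need not be doubling. However, if a factor with
polynomial decay, like the one in the Peetre maximal function, is built into
the reducing operators, then these are always doubling [see \eqref{AQ}]. They
define regularized averages with a Littlewood--Paley estimate (Lemma
\ref{reg}), which control the part of the operator with many vanishing moments.
What remains is a testing condition on polynomials. We remove it by induction
on the dimension of the space of polynomials that the operator can detect.

The article is arranged as follows. Section \ref{s2} contains the
definitions, an embedding lemma, and the doubling reducing operators. In
Section \ref{s3}, we state the testing theorem, prove a dyadic version of it,
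and then deduce it by means of random grids. Section \ref{s4} gives the
applications.

We end with some notation. Cubes are half-open and have edges parallel to the
axes, and $\ell(Q)$ is the edge length of $Q$. For a dyadic cube $Q$, we write
$\wh Q$ for its parent, $Q^{(k)}$ for its $k$th ancestor, and $\ch^i(Q)$ for the
set of its descendants of edge length $2^{-i}\ell(Q)$, which are said to have
\emph{depth} $i$ in $Q$; also $\ch(Q):=\ch^1(Q)$. For a nonnegative definite
matrix $B$, let $|v|_B:=(Bv,v)^{1/2}$. Inequalities between matrices are
inequalities between quadratic forms. The constants implicit in $\ls$ and
$\sim$ depend only on $n$, $m$, $\lambda$, and the constant in \eqref{kernel},
unless otherwise indicated.

\section{Matrix-Valued Measures and Reducing Operators\label{s2}}

\subsection{Matrix-Valued Measures and Singular Integrals}

\begin{definition}
A \emph{matrix-valued measure} on $\rn$ has the form $d\W=W\,d\sigma$, where
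$\sigma$ is a locally finite positive Borel measure and $W$ is a locally
$\sigma$-integrable function whose values are nonnegative definite $m\times m$
matrices. The Hilbert space $L^2(\W)$ consists of the functions
$f:\rn\to\cm$ with $\|f\|_\W^2:=\int(Wf,f)\,d\sigma<\infty$, modulo those of
norm zero.
\end{definition}

We fix two such measures, $d\W=W\,d\sigma$ and $d\V=V\,d\omega$. Let
$\av Q:=\W(Q)^{-1}\int_Q d\W f$, with the Moore--Penrose inverse. Then
$\av Q\one_Q$ is the orthogonal projection of $f$ onto the constant functions
on $Q$. In a dyadic grid, the operators
$\Delta_Qf:=\sum_{K\in\ch(Q)}(\av K-\av Q)\one_K$ are mutually orthogonal
projections.

\begin{definition}
Let $\lambda\in(0,n]$. A \emph{smooth kernel of order $\lambda$} is a
complex-valued function $\ck$, of class $C^{n+2}$ off the diagonal of
$\rn\times\rn$, such that
\begin{equation}\label{kernel}
|\partial_x^\alpha\partial_y^\beta\ck(x,y)|\le
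C_\ck|x-y|^{-\lambda-|\alpha|-|\beta|}\quad\text{if }|\alpha|+|\beta|\le n+2.
\end{equation}
Fix $\chi\in C_{\rm c}^\infty(\rn)$ with $\chi=1$ on $[-1,1]^n$. The
\emph{truncations} of $\ck$ are
$\ck_{a,b}(x,y):=\ck(x,y)[\chi(\frac{x-y}b)-\chi(\frac{x-y}a)]$, where $0<a<b$.
They satisfy \eqref{kernel} uniformly. Let
$$
T_{a,b}f(x):=\int\ck_{a,b}(x,y)\,d\W(y)f(y),\qquad
T_{a,b}^*g(y):=\int\overline{\ck_{a,b}(x,y)}\,d\V(x)g(x).
$$
We denote by $\fn$, $\ft$, and $\ft^*$ the best constants, uniform in $a$, $b$,
the cube $Q$, and $v\in\cm$, in
\begin{gather*}
\|T_{a,b}f\|_\V\le\fn\|f\|_\W,\\
\|\one_QT_{a,b}(v\one_Q)\|_\V\le\ft|v|_{\W(Q)},\qquad
\|\one_QT_{a,b}^*(v\one_Q)\|_\W\le\ft^*|v|_{\V(Q)}.
\end{gather*}
\end{definition}

\begin{definition}
Let $\pi$ be the positive measure
$d\pi(x,y):=\one_{\{x\ne y\}}\tr(V(x)W(y))\,d\omega(x)\,d\sigma(y)$. The
\emph{joint $A_2$ constant} is
$$
\fa:=\sup_{Q}\ell(Q)^{-\lambda}\pi(Q\times Q)^{1/2}.
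$$
\end{definition}

If there are no common point masses, then $\pi(Q\times Q)=\tr(\V(Q)\W(Q))$,
so that $\fa\sim\sup_Q\ell(Q)^{-\lambda}\|\V(Q)^{1/2}\W(Q)^{1/2}\|$. If $k$ is a
scalar kernel vanishing on the diagonal, then the Cauchy--Schwarz inequality
gives
\begin{equation}\label{HS}
\left\|\int k(\cdot,y)\,d\W(y)f(y)\right\|_\V\le\|k\|_{L^2(\pi)}\|f\|_\W.
\end{equation}

\subsection{An Embedding Lemma}

A \emph{finite tree} with root $I$ is a family $\ct=\bigcup_{i=0}^{i_0}\ch^i(I)$.
The next two lemmas adapt the Bellman function with a parameter from \cite{CT},
where the idea is credited to Nazarov.

\begin{lemma}\label{param}
Let $Y$ be a Hilbert space of dimension at most $D$, let $B$ be a nonnegative
quadratic form on $Y$, and let $X$ be an operator on $Y$ with $0\le X\le1$.
Then, for any $x\in Y$,
$$
B(x)\le C_D\int_1^2B\left((1+\tau X)^{-1}x\right)d\tau.
$$
\end{lemma}

\begin{proof}
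By Cramer's rule, $q(\tau):=[\det(1+\tau X)]^2B((1+\tau X)^{-1}x)$ is a
polynomial of degree less than $2D$. Hence $q(0)\le C_D\int_1^2|q|$. It remains
to note that $q(0)=B(x)$ and that $1\le\det(1+\tau X)\le3^D$ on $[1,2]$.
\end{proof}

Let $\ct$ be a finite tree with root $I$. Suppose that each $Q\in\ct$ carries a
Hilbert space $Y_Q$ of dimension at most $D$ and a nonnegative quadratic form
$B_Q$ on $Y_Q$. Suppose also that each nonminimal $Q$ carries a Hilbert space
$Z_Q$ and a linear contraction
$\Gamma_Q:Y_Q\oplus Z_Q\to\bigoplus_{K\in\ch(Q)}Y_K$. A \emph{trajectory from
$R$ with inputs $a_Q\in Z_Q$} is a family $x_Q\in Y_Q$, $Q\subset R$, such that
$(x_K)_{K\in\ch(Q)}=\Gamma_Q(x_Q,a_Q)$ for every nonminimal $Q\subset R$.

\begin{lemma}\label{embed}
Assume that, for any $R\in\ct$, all trajectories from $R$ with zero inputs
satisfy $\sum_{Q\subset R}B_Q(x_Q)\le M\|x_R\|^2$. Then every trajectory from
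$I$ satisfies
$$
\sum_{Q\in\ct}B_Q(x_Q)\le C_DM\Big(\|x_I\|^2+\sum_Q\|a_Q\|^2\Big).
$$
\end{lemma}

\begin{proof}
We may take $M=1$. Let $(X_Rx,x)$ be the sum $\sum_{Q\subset R}B_Q$ along the
trajectory from $R$ which starts at $x$ and has zero inputs. Then
$0\le X_R\le1$. Given any trajectory from $I$ and $\tau\in[1,2]$, let
$$
\varphi_Q:=\min_{w\in Y_Q}\left\{\|x_Q-w\|^2+\tau(X_Qw,w)\right\}.
$$
The minimum is attained at $w_Q:=(1+\tau X_Q)^{-1}x_Q$. Using the components of
$\Gamma_Q(w_Q,0)$ as competitors for the children of $Q$, we obtain
\begin{align*}
\sum_{K\in\ch(Q)}\varphi_K
&\le\|x_Q-w_Q\|^2+\|a_Q\|^2+\tau\left[(X_Qw_Q,w_Q)-B_Q(w_Q)\right]\\
&=\varphi_Q+\|a_Q\|^2-\tau B_Q(w_Q).
\end{align*}
For minimal $Q$ we have $\tau B_Q(w_Q)\le\varphi_Q$. Summing over $Q$ and using
$\varphi_I\le\|x_I\|^2$, we get
$\sum_QB_Q(w_Q)\le\|x_I\|^2+\sum_Q\|a_Q\|^2$. Now integrate in $\tau$ and apply
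Lemma \ref{param}.
\end{proof}

\begin{remark}\label{CET}
Let $Y_Q\subset L^2(\W)$ be the constants on $Q$, let $Z_Q$ be the range of
$\Delta_Q$, and let $\Gamma_Q(x,a)$ be the restrictions of $x+a$ to the
children of $Q$. We then recover the theorem of \cite{CT}: if matrices
$B_Q\ge0$ satisfy $\sum_{Q\subset R}B_Q\le M\W(R)$ for any $R\in\ct$, then
$\sum_Q|\av Q|_{B_Q}^2\ls M\|f\|_\W^2$.
\end{remark}

\subsection{Doubling Reducing Operators}

Fix a cube $I$ and let $\gamma:=2n+1$. All cubes in this subsection are dyadic
subcubes of $I$. We define the \emph{reducing operators}
\begin{equation}\label{AQ}
A_Q:=\Bigg\{\sum_{Q\subset K\subset I}
\left[\frac{\ell(Q)}{\ell(K)}\right]^\gamma\W(K)\Bigg\}^{1/2}.
\end{equation}
Thus $A_Q^2=\W(Q)+2^{-\gamma}A_{\wh Q}^2$, where $A_{\wh I}:=0$. Each $A_Q$ has
the same range $\mathcal E$ as $\W(I)$, and we regard it as an invertible
operator on $\mathcal E$.

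\begin{lemma}\label{doubling}
\begin{enumerate}
\item[\rm(i)] $\W(Q)\le A_Q^2$ and $A_{\wh Q}^2\le2^\gamma A_Q^2$.
\item[\rm(ii)] For any $l\ge0$, $\sum_{L\in\ch^l(K)}\|A_K^{-1}A_L\|^2\le2m$.
\item[\rm(iii)] For any $h\in L^2(\W)$,
$\int_K|A_K^{-1}Wh|\,d\sigma\le\sqrt m\,\|h\|_\W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate from the recursion. Since $2^{n-\gamma}\le1/2$, the
recursion and induction on $l$ give $\sum_{L\in\ch^l(K)}A_L^2\le2A_K^2$.
Conjugating by $A_K^{-1}$ and taking traces proves (ii). Part (iii) follows from
the Cauchy--Schwarz inequality, because
$\int_K\|A_K^{-1}W^{1/2}\|^2\,d\sigma\le\tr(A_K^{-2}\W(K))\le m$.
\end{proof}

Given $R\subset I$ and $f\in L^2(\W)$, we define the \emph{regularized
averages} $c_Q$, $Q\subset R$, by $c_{\wh R}:=0$ and
\begin{equation}\label{cQ}
\delta_Q:=A_Q^{-2}\W(Q)\left(\av Q-c_{\wh Q}\right),\qquad
c_Q:=c_{\wh Q}+\delta_Q,\qquad e_Q:=\av Q-c_Q.
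\end{equation}
This is the classical recursive least squares scheme with a forgetting factor.
Its advantage is that the increments $\delta_Q$ are square summable with
respect to the doubling matrices $A_Q^2$, and not only with respect to $\W(Q)$.

\begin{lemma}\label{reg}
\begin{enumerate}
\item[\rm(i)] $\sum_{Q\subset R}|A_Q\delta_Q|^2\le\|f\|_\W^2$.
\item[\rm(ii)] For any $l\ge1$,
$\sum_{K\subset R}\sum_{L\in\ch^l(K)}|A_L^{-1}\W(L)e_K|^2\ls l^2\|f\|_\W^2$.
\item[\rm(iii)] Let $\nu_Q\ge0$ be matrices, all but finitely many of them
zero, such that, for any $K\subset I$,
\begin{equation}\label{tailcar}
\nu[K]:=\sum_{Q\subset K}\nu_Q\le
\sum_{k\ge0:\ K^{(k)}\subset I}2^{-(\gamma+1/4)k}\W(K^{(k)}).
\end{equation}
Then $\sum_{Q\subset R}|c_Q|_{\nu_Q}^2\ls\|f\|_\W^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (i) and (iii) together. Let
$$
N_Q:=\sum_{Q\subset K\subset I}\left[\frac{\ell(Q)}{\ell(K)}\right]^\gamma\nu[K],
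\qquad
\zeta_Q:=\sum_{Q\subset K\subset R}\left[\frac{\ell(Q)}{\ell(K)}\right]^\gamma
\int_Kd\W f.
$$
Inserting \eqref{tailcar} and changing the order of summation gives
$N_Q\le7A_Q^2$. After dividing all $\nu_Q$ by $7$, we may assume that
$N_Q\le A_Q^2$. For $\tau\ge0$, let $c_Q^\tau:=(A_Q^2+\tau N_Q)^{-1}\zeta_Q$,
$c_{\wh R}^\tau:=0$, $\delta_Q^\tau:=c_Q^\tau-c_{\wh Q}^\tau$, and
$M_Q^\tau:=2^{-\gamma}(A_{\wh Q}^2+\tau N_{\wh Q})$, where $N_{\wh I}:=0$. Since
$\zeta_Q=\int_Qd\W f+M_Q^\tau c_{\wh Q}^\tau$, we have
\begin{equation}\label{normal}
\int_Qd\W f-\left(\W(Q)+\tau\nu[Q]\right)c_Q^\tau=M_Q^\tau\delta_Q^\tau.
\end{equation}
For $\tau=0$ this is the recursion \eqref{cQ}, so $c_Q^0=c_Q$. Let
$\Phi_Q(c):=\|(f-c)\one_Q\|_\W^2+\tau|c|_{\nu[Q]}^2$. Expanding this quadratic
function at $c_Q^\tau$ and using \eqref{normal}, we find that
$$
\Phi_Q(c_{\wh Q}^\tau)-\Phi_Q(c_Q^\tau)
=|\delta_Q^\tau|^2_{\W(Q)+\tau\nu[Q]+2M_Q^\tau}\ge|A_Q\delta_Q^\tau|^2.
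$$
Moreover, $\Phi_Q(c)=\tau|c|_{\nu_Q}^2+\sum_{K\in\ch(Q)}\Phi_K(c)$. Summing
generation by generation gives
$$
\sum_{Q\subset R}\left(|A_Q\delta_Q^\tau|^2+\tau|c_Q^\tau|_{\nu_Q}^2\right)
\le\Phi_R(0)\le\|f\|_\W^2.
$$
The case $\tau=0$ is (i). Since
$A_Qc_Q^\tau=(1+\tau A_Q^{-1}N_QA_Q^{-1})^{-1}A_Qc_Q$, Lemma \ref{param} yields
$|c_Q|_{\nu_Q}^2\ls\int_1^2|c_Q^\tau|_{\nu_Q}^2\,d\tau$, and (iii) follows.

By \eqref{normal}, $\W(L)e_L=M_L^0\delta_L$, and $M_L^0\le A_L^2$. Hence
$$
|A_L^{-1}\W(L)e_K|\le|A_L\delta_L|+|e_L-e_K|_{\W(L)}.
$$
Also $e_L-e_K=\sum_{L\subset P\subsetneq K}(\av P-\av{\wh P}-\delta_P)$, a sum
of $l$ terms. Thus (ii) follows from the Cauchy--Schwarz inequality, (i), and
the orthogonality of the $\Delta_Qf$.
\end{proof}

\section{The Testing Characterization\label{s3}}

\begin{theorem}\label{main}
Let $m,n\in\mathbb N$ and $\lambda\in(0,n]$. Let $\ck$ be a smooth kernel of
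order $\lambda$, and let $\W$ and $\V$ be any $m\times m$ matrix-valued
measures on $\rn$. Then
$$
\max\{\ft,\ft^*\}\le\fn\le C(\fa+\ft+\ft^*),
$$
where $C$ depends only on $n$, $m$, $\lambda$, and $C_\ck$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[(i)] For $m=n=1$ and the Hilbert kernel, Theorem \ref{main} gives the
testing theorem of \cite{LSSU,L,H18}. No scalar two-weight theorem is used in
its proof.
\item[(ii)] The case $m\ge2$ cannot be treated coordinate by coordinate,
because $\tr(\V(Q)\W(Q))$ does not control $\tr\V(Q)\,\tr\W(Q)$.
\item[(iii)] We have not tried to optimize the number of derivatives in
\eqref{kernel} or the dependence of $C$ on $m$.
\end{enumerate}
\end{remark}

Only the upper bound needs a proof. Throughout this section we fix one
truncation and denote it, and its kernel, simply by $T$ and $\ck$. Let
$$
\kappa:=n+1,\qquad\varepsilon:=\frac1{12\kappa},
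$$
and let $r$ be a positive integer, depending only on $n$, which is chosen in
Subsection \ref{s34}. Let $\cp$ be the space of $\cm$-valued polynomials of
degree at most $n$.

\subsection{Dyadic Systems}

Let $\ct$ be a finite tree with root $I$. Suppose that each $Q\in\ct$ carries a
compact, possibly empty, set $F_Q\subset Q$ such that
\begin{equation}\label{good}
\operatorname{dist}(F_Q,K^c)\ge2^{-r-\varepsilon i}\ell(K)
\quad\text{if }K\in\ct\text{ and }Q\in\ch^i(K).
\end{equation}
For a scalar function $\psi\in C^\kappa(\rn)$, let
$\|\psi\|_Q:=\max_{1\le|\alpha|\le\kappa}\ell(Q)^{|\alpha|}
\sup_{F_Q}|\partial^\alpha\psi|$, which is $0$ if $F_Q=\emptyset$.

Suppose further that each $Q\in\ct$ carries a finite-dimensional Hilbert space
$H_Q$, a seminorm $|\cdot|_Q$ on $\cm$, and linear maps $b_Q:\cm\to H_Q$ and
$u_Q:C^\kappa(\rn;\cm)\to H_Q$. Let $\hh_K:=\bigoplus_{Q\subset K}H_Q$, viewed as
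a subspace of $\hh_I$, and let $U_K\phi:=(u_Q\phi)_{Q\subset K}\in\hh_K$. For
$K\in\ct$, $v\in\cm$, and $f\in L^2(\W)$, define
\begin{gather*}
s(K)v:=b_Kv+\sum_{K'\in\ch(K)\cap\ct}U_{K'}T(v\one_{K\setminus K'}),\\
t(K)v:=\sum_{Q\in\ct,\,Q\subset K}s(Q)v,\qquad
\Pi f:=\sum_{K\in\ct}s(K)\av K.
\end{gather*}
Sums involving these objects always run over cubes in $\ct$.

\begin{definition}
These data form a \emph{system} if, for any $Q,K\in\ct$, $i\ge0$, $v\in\cm$, and
$\psi\in C^\kappa(\rn)$,
\begin{enumerate}
\item[(S1)] $\|u_Q(\psi v)\|\le\|\psi\|_Q|v|_Q$;
\item[(S2)] $\sum_{Q\in\ch^i(K)}|\W(K)v|_Q^2\le\ell(K)^{2\lambda}|v|_{\W(K)}^2$;
\item[(S3)] $\|t(K)v\|\le|v|_{\W(K)}$.
\end{enumerate}
The \emph{rank} of the system is $\dim U_I\cp$.
\end{definition}

\begin{proposition}\label{model}
For every system, $\|\Pi\|_{L^2(\W)\to\hh_I}\ls1$.
\end{proposition}

We prove this in Subsection \ref{s33}, after three lemmas. Let
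$X_Q:=U_Q\cp$, and let $P_Q$ be the orthogonal projection onto $X_Q$. Let $D_Q$
be the orthogonal projection onto
$$
\Big(H_Q\oplus\bigoplus_{K\in\ch(Q)}X_K\Big)\ominus X_Q.
$$
By induction from the minimal cubes, the $D_Q$ are mutually orthogonal and
$P_K+\sum_{Q\subset K}D_Q$ is the projection onto $\hh_K$. The construction
follows that of the weighted Alpert wavelets \cite{RSW}, whose vanishing moments
were played against doubling exponents in \cite{S19}. For $x\in\hh_I$ and
$\psi\in C^\kappa(\rn)$, let
\begin{gather*}
\|x\|_{K,i}^2:=\sum_{Q\in\ch^i(K)}\|x_Q\|^2,\qquad
\|x\|_{K,i,*}^2:=\sum_{Q\in\ch^i(K)}\|D_Qx\|^2,\\
[\psi]_K:=\max_{1\le|\alpha|\le\kappa}\sup_{y\in K}\ell(K)^{|\alpha|}
\left[\frac{\operatorname{dist}(y,K^c)}{\ell(K)}\right]^{2\kappa}
|\partial^\alpha\psi(y)|,
\end{gather*}
where $x_Q$ is the component of $x$ in $H_Q$. As $\lambda+\kappa+1\le2\kappa$,
it follows from \eqref{kernel} that
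\begin{equation}\label{kK}
[\ck(\cdot,y)]_K+\ell(K)[\nabla_y\ck(\cdot,y)]_K\ls\ell(K)^{-\lambda}
\quad\text{if }y\notin K.
\end{equation}

\begin{lemma}\label{decay}
Assume {\rm(S1)} and {\rm(S2)}. For any $K\in\ct$, $i\ge0$, $z\in\mathcal E$,
and $\psi\in C^\kappa(\rn)$,
\begin{equation}\label{d1}
2^{i/2}\|U_K(\psi z)\|_{K,i}+2^{i(\kappa-1/4)}\|U_K(\psi z)\|_{K,i,*}
\ls[\psi]_K\,\ell(K)^\lambda|A_K^{-1}z|.
\end{equation}
If $K\ne I$ and $h\in L^2(\W)$ vanishes outside $\wh K\setminus K$, then
\begin{equation}\label{d2}
2^{i/2}\|U_KTh\|_{K,i}+2^{i(\kappa-1/4)}\|U_KTh\|_{K,i,*}\ls\|h\|_\W.
\end{equation}
\end{lemma}

\begin{proof}
Write $z=A_K^2v=\sum_k2^{-\gamma k}\W(K^{(k)})v$. By (S2) for the cubes
$K^{(k)}$, the Cauchy--Schwarz inequality, and $\gamma>2\lambda$,
\begin{equation}\label{d0}
\Big(\sum_{Q\in\ch^i(K)}|z|_Q^2\Big)^{1/2}
\le\ell(K)^\lambda\sum_k2^{(\lambda-\gamma)k}|v|_{\W(K^{(k)})}
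\ls\ell(K)^\lambda|A_K^{-1}z|.
\end{equation}
We may assume that $[\psi]_K\le1$. For $Q\in\ch^i(K)$, \eqref{good} gives
\begin{equation}\label{d3}
\|\psi\|_Q\ls2^{-i(1-2\kappa\varepsilon)}=2^{-5i/6}.
\end{equation}
With (S1) and \eqref{d0}, this bounds the first term of \eqref{d1}.

For the second term, we claim that for each $Q\in\ch^i(K)$ there is a scalar
polynomial $q$ of degree at most $n$ such that
\begin{equation}\label{d4}
\|\psi-q\|_{Q'}\ls2^{-i(\kappa-1/4)}2^{-j/2}
\quad\text{for any }j\ge0\text{ and }Q'\in\ch^j(Q).
\end{equation}
Only cubes with $F_{Q'}\ne\emptyset$ matter. If $Q$ touches $\partial K$, take
$q:=0$. Then \eqref{good} forces $2^{-\varepsilon(i+j)}\ls2^{-i}$, that is,
$2^{-(i+j)/12}\ls2^{-i\kappa}$, and \eqref{d4} follows from \eqref{d3} for $Q'$.
Otherwise $\operatorname{dist}(Q,K^c)\ge\ell(Q)$, and hence
$$
\operatorname{dist}(Q,K^c)\gtrsim\operatorname{dist}(F_{Q'},K^c)
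\gtrsim2^{-\varepsilon(i+j)}\ell(K).
$$
The Taylor polynomial $q$ of degree $n$ of $\psi$ at the center of $Q$ then
satisfies $\|\psi-q\|_{Q'}\ls2^{-j}2^{-i\kappa}2^{(i+j)/6}$. This proves
\eqref{d4}. Since $D_Q$ annihilates $X_Q$, we have
$\|D_QU_K(\psi z)\|\le\|U_Q((\psi-q)z)\|$. Now square, sum over $Q$, and use
(S1), \eqref{d4}, and \eqref{d0} at each depth $i+j$. This completes
\eqref{d1}.

Finally, $U_KTh=\int U_K(\ck(\cdot,y)W(y)h(y))\,d\sigma(y)$. Thus \eqref{d2}
follows from \eqref{d1}, \eqref{kK}, and parts (i) and (iii) of Lemma
\ref{doubling}, the latter applied to $\wh K$.
\end{proof}

In a system, $b_Kv$ is the component of $t(K)v$ in $H_K$. Hence (S3) and
\eqref{d2} give
\begin{equation}\label{mol}
\|s(K)v\|_{K,i}\ls2^{-i/2}|v|_{\W(K)}\quad\text{for any }i\ge0.
\end{equation}

\subsection{Reduction to Polynomials}

\begin{lemma}\label{poly}
Given a system, let $\fb$ be the least constant such that
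$\|\Pi^*x\|_\W\le\fb\|x\|$ for any $R\in\ct$ and $x\in X_R$. Then
$\|\Pi\|\ls1+\fb$.
\end{lemma}

\begin{proof}
Let $v_I:=\av I$ and $v_K:=\av K-\av{\wh K}$ for $K\ne I$. Then
\begin{equation}\label{split}
\Pi f=\sum_Kt(K)v_K=\sum_KP_Kt(K)v_K+\sum_QD_Q\sum_{K\supset Q}t(K)v_K
=:\Pi_1f+\Pi_2f.
\end{equation}

\emph{Step 1) The operator $\Pi_1$.} For nonminimal $Q$, we have
$\Pi\Delta_Qf=\sum_{K\in\ch(Q)}t(K)v_K\in\hh_Q$, and this vector has norm at most
$\|\Delta_Qf\|_\W$ by (S3). If $g\in\hh_I$ and $K\in\ch(Q)$, then $P_Kg$ is the
part of $(D_Q+P_Q)g$ in $\hh_K$. Therefore
$$
(\Pi_1f,g)=(t(I)v_I,P_Ig)+\sum_Q(\Pi\Delta_Qf,D_Qg)
+\sum_Q(\Delta_Qf,\Delta_Q\Pi^*P_Qg)_\W,
$$
with sums over nonminimal $Q$. The first two terms are each at most
$\|f\|_\W\|g\|$ in absolute value. For the third, we use Lemma \ref{embed}. Let
$Y_Q:=X_Q$, let $Z_Q$ be the range of $D_Q$, and let $\Gamma_Q(x,a)$ be the parts
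of $x+a$ in the spaces $\hh_K$, $K\in\ch(Q)$. Let
$B_Q(x):=\|\Delta_Q\Pi^*x\|_\W^2$ for nonminimal $Q$ and $B_Q:=0$ otherwise. The
trajectory from $x\in X_R$ with zero inputs consists of the parts of $x$ in the
spaces $\hh_Q$. Since $\Pi\Delta_Q$ maps into $\hh_Q$, the sum of the $B_Q$ along
it is at most $\|\Pi^*x\|_\W^2\le\fb^2\|x\|^2$. As $(P_Qg)_Q$ is a trajectory with
inputs $D_Qg$, we get $\sum_QB_Q(P_Qg)\ls\fb^2\|g\|^2$. Thus
$\|\Pi_1\|\ls1+\fb$.

\emph{Step 2) The operator $\Pi_2$, up to a diagonal term.} Fix $R\in\ct$ and
let $c_Q,\delta_Q,e_Q$ be as in \eqref{cQ}. For $Q\subset R$, let
$$
L_Q^Rf:=D_Q\Big[t(Q)\av Q+\sum_{Q\subsetneq K\subset R}s(K)\av K\Big].
$$
On $\hh_Q$, the vector $t(K)v$ coincides with
$t(Q)v+\sum_{Q\subsetneq K'\subset K}s(K')v$ whenever $K\supset Q$. Hence
$\Pi_2f=\sum_QL_Q^If$, an orthogonal sum. We claim that
\begin{equation}\label{claim}
\sum_{Q\subset R}\left\|L_Q^Rf-D_Qt(Q)e_Q\right\|^2\ls\|f\|_\W^2.
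\end{equation}
Let $\theta(K):=\sum_{K'\supsetneq K}s(K')$, so that
$D_Qt(K)=D_Qt(I)-D_Q\theta(K)$ for $Q\subset K$. Substituting
$\av K=e_K+\sum_{K\subset K'\subset R}\delta_{K'}$, we obtain
\begin{equation}\label{three}
L_Q^Rf-D_Qt(Q)e_Q=D_Qt(I)c_Q-\sum_{Q\subset K\subset R}D_Q\theta(K)\delta_K
+\sum_{Q\subsetneq K\subset R}D_Qs(K)e_K.
\end{equation}
Since $2(\kappa-1/4)=\gamma+1/2$, \eqref{d2} and the Cauchy--Schwarz inequality
give
\begin{align}\label{tail}
\|\theta(K)v\|_{K,i,*}^2
&\ls\Big[\sum_{k\ge1}2^{-(i+k)(\kappa-1/4)}|v|_{\W(K^{(k)})}\Big]^2\\
&\ls4^{-i}\sum_{k\ge1}2^{-(\gamma+1/4)k}|v|_{\W(K^{(k)})}^2
\le4^{-i}|A_Kv|^2,\notag
\end{align}
where $K^{(k)}\subset I$ in both sums. Here the vanishing moments beat the
doubling exponent.

Define $\nu_Q$ by $|v|_{\nu_Q}:=\|D_Qt(I)v\|$ for $Q\in\ct$, and $\nu_Q:=0$
otherwise. By (S3) and the middle bound in \eqref{tail}, these matrices satisfy
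\eqref{tailcar} up to a constant. So Lemma \ref{reg}(iii) controls the first
term on the right of \eqref{three}. For the second term, we group the pairs
$(Q,K)$ by the depth $i$ of $Q$ in $K$. By the Minkowski inequality,
\eqref{tail}, and Lemma \ref{reg}(i), its $\ell^2$ norm in $Q$ is at most
$$
\sum_{i\ge0}\Big(\sum_{K\subset R}\|\theta(K)\delta_K\|_{K,i,*}^2\Big)^{1/2}
\ls\sum_{i\ge0}2^{-i}\Big(\sum_{K\subset R}|A_K\delta_K|^2\Big)^{1/2}\ls\|f\|_\W.
$$

In the third term, the numbers $|e_K|_{\W(K)}$ need not be square summable, so
we use the smoothness of $\ck$ in $y$. Let $K'\in\ch(K)\cap\ct$, and let $y_L$
denote the center of a cube $L$. For any dyadic $L\in\ch^l(K)$ disjoint from
$K'$, let $\psi_L:=\ck(\cdot,y_L)$ if $l=1$ and
$\psi_L:=\ck(\cdot,y_L)-\ck(\cdot,y_{\wh L})$ if $l\ge2$. Then
$$
T(e_K\one_{K\setminus K'})=\sum_{l\ge1}\
\sum_{L\in\ch^l(K),\,L\cap K'=\emptyset}\psi_L\W(L)e_K,
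$$
with convergence in $C^\kappa$, and $[\psi_L]_{K'}\ls2^{-l}\ell(K)^{-\lambda}$ by
\eqref{kK}. From \eqref{d1} and parts (i) and (ii) of Lemma \ref{doubling}, we
deduce that
\begin{align*}
\|s(K)e_K\|_{K',i,*}
&\ls2^{-i}\sum_{l\ge1}2^{-l}\sum_{L\in\ch^l(K)}|A_K^{-1}\W(L)e_K|\\
&\ls2^{-i}\sum_{l\ge1}2^{-l}
\Big(\sum_{L\in\ch^l(K)}|A_L^{-1}\W(L)e_K|^2\Big)^{1/2}.
\end{align*}
By the Minkowski inequality and Lemma \ref{reg}(ii), the $\ell^2$ norm of the
third term is $\ls\sum_{i,l}2^{-i-l}l\|f\|_\W\ls\|f\|_\W$. This proves
\eqref{claim}.

\emph{Step 3) The diagonal term.} Let $Y_Q\subset L^2(\W)$ be the constants on
$Q$, and let $G_Q:=1-A_Q^{-2}\W(Q)$. Since
$$
\W(Q)^{1/2}G_Q=\left(1-\W(Q)^{1/2}A_Q^{-2}\W(Q)^{1/2}\right)\W(Q)^{1/2}
$$
and $\W(Q)\le A_Q^2$, the matrix $G_Q$ acts as a contraction on $Y_Q$. Let $Z_Q$
be the range of $\Delta_Q$, let $\Gamma_Q(x,a)$ be the restrictions of $G_Qx+a$
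to the children of $Q$, and let $B_Q(v\one_Q):=\|D_Qt(Q)G_Qv\|^2$. This form is
well defined by (S3). By \eqref{cQ}, $x_Q:=(\av Q-c_{\wh Q})\one_Q$ is a
trajectory from $R$ with inputs $\Delta_Qf$, and
$B_Q(x_Q)=\|D_Qt(Q)e_Q\|^2$.

The trajectories from $R$ with zero inputs are those obtained from
$f=v\one_R$. For such $f$ we have $L_Q^Rf=D_Qt(R)v$, so (S3) and \eqref{claim}
give $\sum_{Q\subset R}B_Q(x_Q)\ls|v|_{\W(R)}^2$. Lemma \ref{embed} now shows
that, for $R=I$ and any $f$, $\sum_Q\|D_Qt(Q)e_Q\|^2\ls\|f\|_\W^2$. Using
\eqref{claim} once more, we get $\|\Pi_2\|\ls1$. Together with \eqref{split} and
Step 1), this proves the lemma.
\end{proof}

\subsection{Induction on the Rank\label{s33}}

It remains to bound $\fb$. The idea is as follows. If $U_Sp$ has noticeable
mass far below a cube $S$, then (S2) prevents the operator from seeing the
polynomial $p$ during many generations below $S$. On these generations the rank
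can therefore be lowered.

Let $C_\rho\in[0,\infty]$ be the supremum of $\|\Pi\|$ over all systems of rank
at most $\rho$, for all trees, measures, and truncations.

\begin{lemma}\label{rank}
Let $\rho\ge1$ and let $h_0\ge64n$ be an integer. Every system of rank at most
$\rho$ satisfies
$$
\fb\ls h_0+C_{\rho-1}+h_0^{-1/4}\|\Pi\|,
$$
with an implicit constant independent of $h_0$.
\end{lemma}

\begin{proof}
Let $R\in\ct$, $p\in\cp$, and $g:=U_Rp$ with $\|g\|=1$. We shall \emph{delete}
some cubes $Q\subset R$ in such a way that
\begin{equation}\label{goal}
\sum_{Q\ \rm deleted}\|g_Q\|^2\ls h_0^{-1/2}
\quad\text{and}\quad\|\Lambda\Pi\|\ls h_0+C_{\rho-1},
\end{equation}
where $\Lambda$ is the projection onto the sum of the $H_Q$ over the undeleted
$Q\subset R$. Writing $g=\Lambda g+(g-\Lambda g)$ then proves the lemma.

\emph{Step 1) Tops and blocks.} Declare $R$ to be a \emph{top}, and process the
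tops in order of decreasing size. When a top $S$ is reached, let $g^{S,i}$ be the
part of $g$ on the cubes of $\ch^i(S)$ not deleted so far. Let
$\mu_i:=\|g^{S,i}\|^2$ and $\mu(S):=\sum_i\mu_i$. If $\mu(S)=0$, let $h(S):=0$.
Otherwise let $h=h(S)$ be the largest integer with
\begin{equation}\label{height}
\mu_h\ge2^{-h/2-2}\mu(S).
\end{equation}
It exists because $\sum_{i\ge0}2^{-i/2-2}<1$. We distinguish two cases.

Case 1) $h\le h_0$. The \emph{block} $\cb(S)$ consists of the cubes of $\ct$ of
depth at most $h_0$ in $S$. We delete all deeper cubes, at a loss of mass
$\ls2^{-h_0/2}\mu(S)$. No new tops are created.

Case 2) $h>h_0$. By averaging, there is an integer
$j\in[\frac h{32n},\frac h{16n}]$ such that
$\sum_{j\le i<j+\sqrt h}\mu_i\ls h^{-1/2}\mu(S)$. We delete the cubes whose depth
in $S$ lies in $[j,j+\sqrt h)$ or exceeds $h$, at a loss of mass
$\ls h^{-1/2}\mu(S)$. The block $\cb(S)$ consists of the cubes of depth less than
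$j$ in $S$. All cubes $S'\in\ch^j(S)$ become tops, although they are deleted.
They satisfy
\begin{equation}\label{geom}
h(S')\le h-j\le\Big(1-\frac1{32n}\Big)h(S).
\end{equation}

By \eqref{geom}, the sum of $h(S)^{-1/2}$ over the tops of Case 2) containing a
given cube is $\ls h_0^{-1/2}$. The tops of Case 1) are disjoint. The first
estimate in \eqref{goal} follows. The blocks are pairwise disjoint, and they
contain every undeleted $Q\subset R$ together with all its ancestors in $R$.

\emph{Step 2) Separation of the blocks.} By \eqref{mol},
$\|\Lambda\sum_{K\supsetneq R}s(K)\av K\|\ls\sum_k2^{-k/2}\|f\|_\W\ls\|f\|_\W$.
The rest of $\Lambda\Pi f$ is $\sum_S(\Pi^Sf+\Theta^Sf)$, where $\Pi^Sf$ and
$\Theta^Sf$ are the parts of $\Lambda\sum_{K\in\cb(S)}s(K)\av K$ on the cubes
inside and outside $\cb(S)$, respectively.

In Case 1), $\Theta^S=0$. In Case 2), an undeleted cube outside $\cb(S)$ has
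depth at least $\sqrt h$ in any $K\in\cb(S)$ containing it. The vectors
$s(K)\av K$ of one generation are orthogonal, and $\cb(S)$ has at most $h$
generations. So \eqref{mol} gives
$\|\Theta^Sf\|\ls h2^{-\sqrt h/2}\|f\one_S\|_\W$. By \eqref{geom}, tops with the
same value of $h$ are disjoint. Hence, for any family $\mathcal S$ of tops,
\begin{equation}\label{spill}
\Big\|\sum_{S\in\mathcal S}\Theta^Sf\Big\|
\ls\sum_{h\ge1}h2^{-\sqrt h/2}\|f\|_\W\ls\|f\|_\W.
\end{equation}
For a top $S_0$, we have
$\Lambda t(S_0)v=\sum_{S\subset S_0}(\Pi^S+\Theta^S)(v\one_{S_0})$. The operators
$\Pi^S$ have orthogonal ranges, so (S3) and \eqref{spill} yield
$$
\sum_{S\subset S_0}\|\Pi^S(v\one_S)\|^2\ls|v|_{\W(S_0)}^2.
$$
Passing to maximal tops, we see that this holds for any $S_0\in\ct$. Remark
\ref{CET} then gives $\sum_S\|\Pi^S(\av S\one_S)\|^2\ls\|f\|_\W^2$. Moreover,
$$
\Pi^Sf=\Pi^S(\av S\one_S)+\Pi^S\Big(\sum_{K\in\cb(S)}\Delta_Kf\Big),
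$$
and the functions in the last parentheses are mutually orthogonal. We conclude
that
\begin{equation}\label{blocks}
\|\Lambda\Pi\|\ls1+\max_S\|\Pi^S\|.
\end{equation}

\emph{Step 3) One block.} In Case 1), \eqref{mol} gives $\|\Pi^S\|\ls h_0$. Let
$S$ be as in Case 2). Then $\Pi^S$ is the operator of the system on the tree
$\cb(S)$ obtained by replacing $b_Q$ and $u_Q$ by zero on the deleted cubes.
Define a linear functional on $\cp$ by
$$
\xi(q):=\mu_h^{-1}\left(U_Sq,g^{S,h}\right),
$$
where $U_S$ refers to the original system. Then $\xi(p)=1$, and $\xi$ vanishes
on $\mathcal Z:=\{q\in\cp:U_Iq=0\}$. By (S1), $\mathcal Z$ contains the
constants. By \eqref{d1} and \eqref{height}, for any scalar polynomial $q$ of
degree at most $n$ and any $z\in\mathcal E$,
\begin{equation}\label{xi}
\mu(S)^{1/2}|\xi(qz)|\ls2^{-h/4}[q]_S\,\ell(S)^\lambda|A_S^{-1}z|.
\end{equation}

For each undeleted $Q\in\cb(S)$ with $F_Q\ne\emptyset$, fix a point of $F_Q$, let
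$\mathcal J_Q\phi$ be the Taylor polynomial of degree $n$ of $\phi$ at that
point, and define
$$
u_Q''\phi:=\xi(\mathcal J_Q\phi)\,u_Qp,\qquad
|z|_Q'':=\|u_Qp\|\sup_{\|\psi\|_Q\le1}|\xi((\mathcal J_Q\psi)z)|.
$$
On the other cubes of $\cb(S)$, let both be zero. Then $u''_Q$ and
$|\cdot|_Q''$ satisfy (S1). The numbers $\|u_Qp\|^2$ that occur here have sum at
most $\mu(S)$, and $[\mathcal J_Q\psi]_S\ls2^{nj}\|\psi\|_Q$. For $K\in\cb(S)$,
we also have $\ell(S)\le2^j\ell(K)$ and $|A_S^{-1}\W(K)v|\le|v|_{\W(K)}$. Since
$(n+\lambda)j\le h/8$, \eqref{xi} implies that
$$
\Big[\sum_{Q\in\cb(S)}\left(|\W(K)v|_Q''\right)^2\Big]^{1/2}
\ls2^{-h/8}\ell(K)^\lambda|v|_{\W(K)}.
$$
Thus $u''$ satisfies (S2) with a gain of $2^{-h/8}$. Let $s''$, $t''$, and
$\Pi''$ be built on $\cb(S)$ from $u_Q''$ and $b_Q'':=0$. By \eqref{d2},
$\|s''(K)v\|\ls2^{-h/8}|v|_{\W(K)}$. Summing over at most $h$ generations, we get
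$$
\|\Pi''\|\ls1\quad\text{and}\quad\|t''(K)v\|\ls|v|_{\W(K)}.
$$
It follows that $\Pi^S-\Pi''$ is a bounded multiple of the operator of a system
on $\cb(S)$. Up to that factor, its data on the undeleted cubes are $b_Q$,
$u_Q-u_Q''$, and $|\cdot|_Q+|\cdot|_Q''$. Since $\mathcal J_Q$ is the identity on
$\cp$, all the maps $u_Q-u_Q''$ annihilate both $\mathcal Z$ and
$p\notin\mathcal Z$. So this system has rank at most $\rho-1$, and
$\|\Pi^S\|\ls1+C_{\rho-1}$. With \eqref{blocks}, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
In rank zero, $\fb=0$, so $C_0\ls1$ by Lemma \ref{poly}. For a system of rank at
most $\rho$, Lemmas \ref{poly} and \ref{rank} give
$\|\Pi\|\le C(h_0+C_{\rho-1}+h_0^{-1/4}\|\Pi\|)$. The tree is finite, so
$\|\Pi\|<\infty$. Fixing $h_0$ with $Ch_0^{-1/4}\le1/2$, we obtain
$C_\rho\ls1+C_{\rho-1}$. As the rank never exceeds $\dim\cp$, the proposition
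follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}\label{s34}}

We use random grids, good cubes, and boundary strips as in Nazarov, Treil, and
Volberg \cite{NTV}, and we insert goodness by conditioning as in \cite{H12}.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $M:=\fa+\ft+\ft^*\in(0,\infty)$; if $\fa=0$, then $T=0$ by
\eqref{HS}. Let $N$ be the norm of the fixed truncation $T$. Its kernel is
bounded and vanishes for small and for large $|x-y|$. Applying \eqref{HS} to
pairs of cubes of one large size, we see that $N<\infty$. We must show that
$N\ls M$.

Let $\beta_j$, $j\in\mathbb Z$, be independent and uniform in $\{0,1\}^n$, and let
$\cd_k$ be the standard dyadic cubes of edge length $2^{-k}$ translated by
$\sum_{j>k}2^{-j}\beta_j$. Let $\cd'$ be an independent copy of
$\cd:=\bigcup_k\cd_k$. Let $E_kf:=\sum_{Q\in\cd_k}\av Q\one_Q$. Let $E_k'$ and
$\Delta_J'$ be the analogous projections in $L^2(\V)$ for $\cd'$, and let $E_P'$
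be the projection in $L^2(\V)$ onto the constants on $P$.

Let $f$ and $g$ be continuous and supported in a cube $Q_0$, with
$\|f\|_\W=\|g\|_\V=1$. Fix $k_0<k_1$ with $2^{-k_0}\ge\ell(Q_0)$, and let
$f_k:=(E_kf+E_{k+1}f)/2$ and $g_k:=(E_k'g+E_{k+1}'g)/2$. Then
\begin{align}\label{tele}
(TE_{k_1}f,E_{k_1}'g)_\V={}&(TE_{k_0}f,E_{k_0}'g)_\V
+\sum_{k=k_0}^{k_1-1}(Tf_k,E_{k+1}'g-E_k'g)_\V\\
&+\sum_{k=k_0}^{k_1-1}(E_{k+1}f-E_kf,T^*g_k)_\W.\notag
\end{align}
As $k_1\to\infty$, the left-hand side tends to $(Tf,g)_\V$, uniformly in the
grids. We show that, for any $\eta\in(0,1)$, the expected absolute value of each
term on the right is at most $C_\eta M+C\eta^{1/2}N$. This gives
$N\le C_\eta M+C\eta^{1/2}N$, and a small $\eta$ finishes the proof.

\emph{Step 1) Nearby cubes.} Let $P\in\cd'$, and let $h$ be supported in a fixed
dilate of $P$. Split $h$ into its parts on $P$, on
$P^\eta:=(1+\eta)P\setminus P$, and on the rest. Use the dual testing condition
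for the first part, the norm $N$ for the second, and \eqref{HS} for the third.
This gives
\begin{equation}\label{near}
\|E_P'Th\|_\V\le C_\eta M\|h\|_\W+N\|h\one_{P^\eta}\|_\W.
\end{equation}
For any $y$ and $k$,
\begin{equation}\label{strip}
\mathbb E\sum_{P\in\cd_k'}\one_{P^\eta}(y)=(1+\eta)^n-1\ls\eta.
\end{equation}
The function $E_{k_0}f$ is independent of $\cd'$, and at most $2^n$ cubes of
$\cd'_{k_0}$ meet $Q_0$. So \eqref{near} and \eqref{strip} bound the first term
of \eqref{tele} as required.

\emph{Step 2) Good cubes.} The two sums in \eqref{tele} are symmetric, and we
treat the first one. By the Cauchy--Schwarz inequality, it suffices to prove
that
\begin{equation}\label{square}
\mathbb E\sum_{k=k_0}^{k_1-1}\ \sum_{J\in\cd_k',\,J\cap Q_0\ne\emptyset}
\|\Delta_J'Tf_k\|_\V^2\le C_\eta M^2+C\eta N^2.
\end{equation}
Call a cube $J\in\cd_k'$ in this sum \emph{good} if, for every $j\ge r$, it lies
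in some $K\in\cd_{k-j}$ with
$\operatorname{dist}(J,K^c)\ge2^{-\varepsilon j}\ell(K)$. Let $J^+$ be the cube
$K$ for $j=r$. Condition on $\cd'$ and on $(\beta_j)_{j>k}$, which together
determine $\|\Delta_J'Tf_k\|_\V$. Then $\cd_{k-j}$ is uniformly distributed among
$2^{jn}$ translates, so $J$ fails to be good with probability
$\ls\sum_{j\ge r}2^{-\varepsilon j}$. Fix $r$ so that this probability is at most
$1/2$. At the cost of a factor $2$, we may now keep only the good cubes in
\eqref{square}.

\emph{Step 3) The system.} Almost surely, some $I\in\cd$ with
$\ell(I)\ge2^{r-k_0}$ contains $Q_0$. Let $\ct$ consist of its dyadic subcubes of
edge length at least $2^{-k_1}$. It contains all the cubes $J^+$. For $Q\in\ct$,
with $J$ running over the good cubes with $J^+=Q$, let
$$
F_Q:=\bigcup_J\overline J,\qquad u_Q:=\sum_J\Delta_J',\qquad
b_Qv:=u_QT(v\one_Q),\qquad|z|_Q:=\sup_{\|\psi\|_Q\le1}\|u_Q(\psi z)\|_\V,
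$$
and let $H_Q$ be the range of $u_Q$. Then \eqref{good} and (S1) hold. Since
$t(K)v=U_KT(v\one_K)$, we have $\|t(K)v\|\le\ft|v|_{\W(K)}$.

To check (S2), fix $y\in\rn$. On each $J$, subtract from $\psi$ its value at $y$
if $y\in J$, and its value at the center of $J$ otherwise. This shows that
$|z|_Q\ls|z|_{\V(Q\setmin\{y\})}$. Taking $z=W(y)v$, we get
$$
|W(y)v|_Q\ls\left[\tr\left(\V(Q\setminus\{y\})W(y)\right)\right]^{1/2}|v|_{W(y)}.
$$
Integration over $K$ gives $|\W(K)v|_Q^2\ls\pi(Q\times K)|v|_{\W(K)}^2$. Hence
(S2) holds with an extra factor $C\fa^2$. After division by $CM$, the data
therefore form a system, and Proposition \ref{model} gives $\|\Pi f\|\ls M$.

\emph{Step 4) Conclusion.} Let $Q\in\ct\cap\cd_{k-r}$ with $k_0\le k<k_1$. Since
$f_k$ vanishes outside $I$,
$$
u_QTf_k=(\Pi f)_Q+u_QT\left[(f_k-\av Q)\one_Q\right]
+\sum_{Q\subset K\subsetneq I}u_QT\left[(f_k-\av{\wh K})\one_{\wh K\setminus K}\right].
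$$
The sum over good cubes in \eqref{square} is $\sum_Q\|u_QTf_k\|_\V^2$. The first
term contributes $\ls M^2$ by Step 3).

In the third term, fix the depth $i$ of $Q$ in $K$, so that $K$ determines $k$.
By orthogonality, $\sum_K\|(f_k-\av{\wh K})\one_{\wh K}\|_\W^2\ls i+r$. By
\eqref{d2} and the Minkowski inequality, the $\ell^2$ norm of this term is
$\ls M\sum_i2^{-i/2}(i+r)^{1/2}\ls M$.

In the second term, the functions $h_Q:=(f_k-\av Q)\one_Q$, $Q\in\cd_{k-r}$, are
independent of $\cd'$, and $\sum_k\sum_Q\|h_Q\|_\W^2\le r+1$. Moreover,
$$
\|u_QTh_Q\|_\V^2\le\sum_{P\in\cd_{k+1}',\,P\subset Q}\|E_P'Th_Q\|_\V^2.
$$
By \eqref{near} and \eqref{strip}, the expected contribution of this term is at
most $C_\eta M^2+C\eta N^2$. This proves \eqref{square}, and hence the theorem.
\end{proof}

\section{Applications\label{s4}}

For the classical operators, the $A_2$ condition is also necessary. Let
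$\mathbf k=(k_1,\dots,k_D)$ be smooth and nowhere zero on $\rn\setminus\{0\}$ and
positively homogeneous of degree $-\lambda$, where $\lambda\in(0,n]$. Examples
are the Hilbert kernel $1/x$, the Riesz kernels $x/|x|^{\lambda+1}$, and the
Cauchy and Beurling kernels $1/z$ and $1/z^2$. We write $\fn$, $\ft$, and
$\ft^*$ for the sums over $i$ of the constants of the kernels $k_i(x-y)$.

\begin{theorem}\label{riesz}
For any such $\mathbf k$ and any $m\times m$ matrix-valued measures $\W$ and
$\V$,
$$
\fn\sim\fa+\ft+\ft^*,
$$
with constants depending only on $m$ and $\mathbf k$.
\end{theorem}

\begin{proof}
By Theorem \ref{main}, it suffices to show that $\fa\ls\fn$. We use Schur
multipliers, as in \cite{LT13,LT20}. The function
$\phi_i:=\chi\overline{k_i}/|\mathbf k|^2$ has an integrable Fourier transform.
Indeed, in a smooth dyadic decomposition, its piece on $|x|\sim2^{-j}$ has a
Fourier transform of $L^1$ norm $\ls2^{-j\lambda}$. Write
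$\phi_i(x)=\int e^{\sqrt{-1}\,x\cdot\xi}w_i(\xi)\,d\xi$ with $w_i\in L^1(\rn)$.
For distinct $x,y$ in a cube $Q$,
$$
1=\ell(Q)^\lambda\sum_i\int k_i(x-y)\,
e^{\sqrt{-1}\,(x-y)\cdot\xi/\ell(Q)}w_i(\xi)\,d\xi.
$$
Let $E,F\subset Q$ be disjoint compact sets, and choose a truncation which does
not change the kernels on $E\times F$. Multiplication by a unimodular scalar
function is unitary on $L^2(\W)$ and on $L^2(\V)$. Hence the operator
$f\mapsto\one_E\int_Fd\W f$ has norm $\ls\ell(Q)^\lambda\fn$. This norm equals
$\|\V(E)^{1/2}\W(F)^{1/2}\|$, and therefore
$$
\tr(\V(E)\W(F))\ls\ell(Q)^{2\lambda}\fn^2.
$$
By inner regularity, the same holds for all disjoint Borel sets $E,F\subset Q$.

Now put each cube of $\ch^l(Q)$ into $E$ or into $F$, independently and with
equal probabilities. Taking expectations gives
$\sum_{P\ne P'}\tr(\V(P)\W(P'))\ls\ell(Q)^{2\lambda}\fn^2$, where
$P,P'\in\ch^l(Q)$. As $l\to\infty$, the left-hand side increases to
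$\pi(Q\times Q)$.
\end{proof}

We state the case of the Hilbert transform with two matrix weights separately.

\begin{corollary}
Let $W$ and $V$ be $m\times m$ matrix weights on $\mathbb R$, with $W$ invertible
almost everywhere and $W^{-1}$ and $V$ locally integrable. The truncated Hilbert
transforms $H_{a,b}$ are uniformly bounded from $L^2(W)$ to $L^2(V)$ if and only
if there is a constant $C$ such that, for all intervals $Q$, all $v\in\cm$, and
all $a<b$,
\begin{gather*}
\Big\|\Big(\frac1{|Q|}\int_QV\Big)^{1/2}
\Big(\frac1{|Q|}\int_QW^{-1}\Big)^{1/2}\Big\|\le C,\\
\int_Q\left|V^{1/2}H_{a,b}(\one_QW^{-1}v)\right|^2dx
\le C\int_Q|W^{-1/2}v|^2\,dx,\\
\int_Q\left|W^{-1/2}H_{a,b}(\one_QVv)\right|^2dx\le C\int_Q|V^{1/2}v|^2\,dx.
\end{gather*}
\end{corollary}

\begin{proof}
Apply Theorem \ref{riesz} with $d\W:=W^{-1}dx$ and $d\V:=V\,dx$. The map
$f\mapsto W^{-1}f$ is unitary from $L^2(\W)$ onto $L^2(W)$.
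\end{proof}

Since the densities may have rank one, Theorem \ref{riesz} also applies to scalar
kernels with no smoothness at all. These include the kernels
$\sum_ip_i(x)\overline{q_i(y)}/(x-y)$ of integrable operators.

\begin{corollary}
Let $\sigma$ and $\omega$ be locally finite positive Borel measures on $\rn$, and
let $p\in L^2_{\rm loc}(\omega;\cm)$ and $q\in L^2_{\rm loc}(\sigma;\cm)$. The
truncations of the operator with kernel $(p(x),q(y))\,\mathbf k(x-y)$ are
uniformly bounded from $L^2(\sigma)$ to $L^2(\omega;\mathbb C^D)$ if and only if
$$
\sup_Q\ell(Q)^{-2\lambda}\iint_{x,y\in Q,\ x\ne y}|(p(x),q(y))|^2
\,d\omega(x)\,d\sigma(y)<\infty
$$
and each component $S$ of each truncation satisfies, uniformly in the truncation
and the cube $Q$,
$$
\|\one_QS(\phi\one_Q)\|_{L^2(\omega)}\le C\|\phi\one_Q\|_{L^2(\sigma)},\qquad
\|\one_QS^*(\psi\one_Q)\|_{L^2(\sigma)}\le C\|\psi\one_Q\|_{L^2(\omega)}
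$$
for any $\phi\in\operatorname{span}\{q_1,\dots,q_m\}$ and
$\psi\in\operatorname{span}\{p_1,\dots,p_m\}$.
\end{corollary}

\begin{proof}
Let $d\W:=\overline q\,q^{T}d\sigma$ and $d\V:=\overline p\,p^{T}d\omega$. The maps
$f\mapsto q^Tf$ and $g\mapsto p^Tg$ identify $L^2(\W)$ and $L^2(\V)$ with
$L^2(\one_{\{q\ne0\}}\sigma)$ and $L^2(\one_{\{p\ne0\}}\omega)$. They carry the
operator and the conditions of Theorem \ref{riesz} to those in the statement.
\end{proof}

\end{document}
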